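\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\con}{\mathbin{\lrcorner}}
\newcommand{\co}{\colon\thinspace}

\begin{document}

\title{Equations for orthogonal and symplectic conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

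\keywords{symplectic reduction, nilpotent orbit, defining equations, minors, Pfaffians}
\subjclass[2020]{Primary 13A50, 17B08; Secondary 14M12, 53D20}

\begin{abstract}
We find generators for the ideal of the closure of every adjoint orbit of the
complex orthogonal group $\OO_n$ and of the complex symplectic group. The ideal
is always generated by linear combinations of minors. For a nilpotent orbit,
the generators are homogeneous parts of minors and Pfaffians of the resolvent,
in degrees that are read off from the Jordan type. This is the orthogonal and
symplectic counterpart of Weyman's theorem for $\GL_n$, and it includes the
orbit closures that are not normal. As applications, we present the
scheme-theoretic intersection of a nilpotent orbit closure with a Cartan
subalgebra, and we confirm the description of the relations of the symplectic
quotient at zero angular momentum that was expected by Cape, Herbig and Seaton.
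\end{abstract}

\maketitle


\section{Introduction}
\label{sec:Intro}

In this paper, we determine the relations of the symplectic quotients that arise
as closures of conjugacy classes in the orthogonal and symplectic Lie algebras.
The simplest of them is the reduced phase space of $k$ particles with no total
angular momentum, whose complexification is the closure of a class of square-zero
matrices in $\mathfrak{sp}_{2k}$ \cite{LMS}. J. Cape, H.-C. Herbig and C. Seaton
\cite{CHS} found quadrics and minors that cut out this variety. They checked for
small $k$ that these generate the whole ideal of relations, and they expected the
same for all $k$. By a construction of H. Kraft and C. Procesi \cite{KP79,KP82},
every nilpotent orbit closure of a classical group is a complex symplectic
quotient; see also \cite{HSS}. Their question is therefore the first case of an
old problem, that of finding the equations of a conjugacy class.

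For $\GL_n$, generators were proposed by C. De Concini and C. Procesi \cite{DP} and
by T. Tanisaki \cite{Tanisaki}. After partial results \cite{Strickland,ES}, the
problem was solved by J. Weyman \cite{Weyman89}, and H. Huang \cite{Huang} later
extracted minimal generators. For the other classical groups, generators are known
for the regular orbit \cite{Kostant}, the subregular orbit \cite{Broer}, certain
Richardson orbits \cite{JS}, and some further special families, including the
minimal orbit; see \cite[Chapter 8]{WeymanBook}. As far as we know, there has been
no answer for an arbitrary orbit. One difficulty is that Weyman's method computes
with a desingularization, whereas orthogonal and symplectic orbit closures need not
be normal. Another is that the equations for $\GL_n$ do not restrict to a radical
ideal (see Section \ref{sec:Computations}).

Here we solve the problem for all adjoint orbits of $\OO_n$ and $\Sp_n$. Regard
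$(1-X)^{-1}$ as a bilinear form. Multiply its $r\times r$ minors, and the
$2r\times 2r$ Pfaffians of its alternating part, by $\det(1-X)$. This produces
polynomials in $X$, which we call $M_r$ and $P_r$. Our main result, Theorem
\ref{thrm:Main}, states that \emph{the ideal of a nilpotent orbit closure is
generated by the coefficients of the characteristic polynomial together with, for
each $r$, one homogeneous part of $M_r$ and one of $P_r$}. The degrees of these parts
are given by Equation \eqref{eq:Degrees}. In Section \ref{sec:Arbitrary}, we pass
to orbits that are not nilpotent and show that \emph{the ideal of any adjoint orbit
closure is generated by linear combinations of minors}.

The geometric input is the theorem of Kraft and Procesi that the zero fiber of their
moment map is reduced; it is recalled in Section \ref{sec:Setup}. In Section
\ref{sec:Descent}, we combine it with the fundamental theorems of invariant theory to
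carry equations from an orbit to the orbit whose Young diagram has one more column.
In general, this process creates new kinds of equations at every step. The main
point is that $M_r$ and $P_r$ reproduce themselves. For the minors, this depends on an
auxiliary action of $\SL_2$, of the kind familiar from skew Howe duality \cite{Howe}.
Section \ref{sec:Nilpotent} contains the proof of the main theorem and the two
applications, and Section \ref{sec:Computations} contains examples.

We work over $\C$ and do not claim that our generators are minimal. As in
\cite{KP82}, orbits are taken under the full isometry group. When an $\OO_n$-orbit
splits into two $\SO_n$-orbits, which for nilpotent orbits happens only for very even
partitions, we obtain the ideal of the union of the two closures and not those of
the separate components.


\section{Setup and notation}
\label{sec:Setup}

Let $W$ be a complex vector space of dimension $n$ with a nondegenerate bilinear form
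$(\,,)$ that is either symmetric or alternating. We call $W$ \emph{orthogonal} and put
$\delta=1$ in the first case, and we call $W$ \emph{symplectic} and put $\delta=0$ in
the second. Let $G(W)$ be the group of all isometries of $W$ and $\g(W)$ its Lie
algebra. For $X\in\g(W)$, the form $(w,X^jw')$ is alternating if
$j\equiv\delta\pmod 2$ and symmetric otherwise, and $\det(1-X)=\det(1+X)$. For
$x\in\g(W)$, we write $O_x$ for its $G(W)$-orbit and $I_x\subset\C[\g(W)]$ for the
ideal of all polynomials that vanish on $\overline{O_x}$. The \emph{entries} of a
polynomial map with values in a vector space are its compositions with linear
functionals.

For $s=1,2$, let $\Lambda_s(W)$ be the exterior algebra of $(W\otimes\C^s)^\ast$.
Choose a basis $e_1,\dots,e_n$ of $W$, let $c_1,c_2$ be the standard basis of $\C^2$,
and let $\xi_a,\eta_a$ be the basis dual to $e_a\otimes c_1$, $e_a\otimes c_2$. We
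identify $\Lambda_1(W)$ with the algebra generated by the $\xi_a$. For $T\in\End(W)$,
put
\[
    (\xi,T\eta)=\sum_{a,b}(e_a,Te_b)\,\xi_a\wedge\eta_b,
    \qquad
    (\xi,T\xi)=\sum_{a,b}(e_a,Te_b)\,\xi_a\wedge\xi_b.
\]
These elements do not depend on the basis, and they commute with one another. For
$r\geq0$ and $X\in\g(W)$, define
\begin{equation}
\label{eq:DefMP}
\begin{split}
    M_r(X)&=\frac{1}{r!}\det(1-X)\,\big(\xi,(1-X)^{-1}\eta\big)^r\ \in\Lambda_2(W),
    \\
    P_r(X)&=\frac{1}{r!}\det(1-X)\,\big(\xi,(1-X)^{-1}\xi\big)^r\ \in\Lambda_1(W).
\end{split}
\end{equation}
By Jacobi's formula for the minors of an inverse, the entries of $M_r$ are the linear
combinations of the $(n-r)\times(n-r)$-minors of $1-X$. Hence $M_r$ is a
$G(W)$-equivariant polynomial map of degree at most $n-r$. The same holds for $P_r$,
which is obtained from $M_r$ by substituting $\xi$ for $\eta$. Moreover,
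\begin{equation}
\label{eq:AltPart}
    \big(\xi,(1-X)^{-1}\xi\big)=\big(\xi,X^\delta(1-X^2)^{-1}\xi\big),
\end{equation}
so $P_r$ records the $2r\times2r$ Pfaffians of this alternating form.

Let $M_{r,p}$ and $P_{r,p}$ be the homogeneous parts of degree $p$, taken to be zero
for $p<0$. Their entries are linear combinations of $p\times p$-minors of $X$. The
$M_{0,p}=P_{0,p}$ are the coefficients of the characteristic polynomial, and
$P_{r,p}=0$ unless $p\equiv\delta r\pmod2$. Modulo the $M_{0,p}$ with $p\geq1$, we have
\begin{equation}
\label{eq:Explicit}
    M_{r,p}\equiv\frac1{r!}\sum_{j_1+\dots+j_r=p}
    (\xi,X^{j_1}\eta)\cdots(\xi,X^{j_r}\eta),
\end{equation}
and likewise for $P_{r,p}$ with $\xi$ in place of $\eta$.

Let $x\in\g(W)$ be nilpotent, and put $m_j=\rk x^j$ for $j\geq0$, so that $m_0=n$. For
$r\geq0$, define
\begin{equation}
\label{eq:Degrees}
    a_r(x)=\min_{j\geq0}\big(m_j+r(j-1)\big),
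    \qquad
    b_r(x)=\min_{\substack{j\geq0\\ j\equiv\delta\ (\mathrm{mod}\ 2)}}
        \big(m_j+r(j-2)\big).
\end{equation}
If the Jordan blocks of $x$ have sizes $\lambda_1\geq\lambda_2\geq\cdots$, padded with
zeros, then $a_r(x)=\lambda_1+\dots+\lambda_r-r$. As an alternating form has even rank,
$b_r(x)\equiv\delta r\pmod 2$.

Now let $V$ be a space of dimension $m$ whose type is opposite to that of $W$, and
let $L=\Hom(W,V)$. The adjoint of $A\in L$ is defined by $(Aw,v)=(w,A^\ast v)$. The
moment maps for the actions of $G(W)$ and $G(V)$ on $L$ are
\[
    \rho\co L\to\g(W),\quad \rho(A)=A^\ast A,
    \qquad\qquad
    \pi\co L\to\g(V),\quad \pi(A)=AA^\ast.
\]
Let $v_i$ and $v^i$ be bases of $V$ such that $(v^i,v_j)$ is $1$ for $i=j$ and $0$
otherwise. For $c,c'\in\C^s$, we call
\[
    \iota_{c,c'}=\sum_i(v^i\otimes c)\wedge(v_i\otimes c')
    \in{\textstyle\bigwedge}^2(V\otimes\C^s)
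\]
a \emph{basic bivector}. It is $G(V)$-invariant. It is symmetric in $c,c'$ if $V$ is
symplectic and antisymmetric if $V$ is orthogonal. We use the fundamental theorems of
invariant theory in the following form.

\begin{theorem}[\cite{Weyl,GW}]
\label{thrm:Fundamental}
\leavevmode
\begin{itemize}
\item[({\it i.})] The map $\rho^\ast\co\C[\g(W)]\to\C[L]^{G(V)}$ is surjective. Its
kernel is generated by the $(m+1)\times(m+1)$-minors of $X$ if $V$ is orthogonal, and
by the $(m+2)\times(m+2)$ Pfaffians of the form $(w,Xw')$ if $V$ is symplectic.
\item[({\it ii.})] The $G(V)$-equivariant polynomial maps
$L\to\bigwedge(V\otimes\C^s)$ are generated over $\C[L]^{G(V)}$ by the maps
$A\mapsto\kappa\wedge(A\otimes1)z$, where $z\in\bigwedge(W\otimes\C^s)$ and $\kappa$ is a
product of basic bivectors, possibly empty.
\end{itemize}
\end{theorem}

To obtain ({\it ii.}), note that $\bigwedge^j(V\otimes\C^s)$ is a quotient of a sum of
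copies of $V^{\otimes j}$. By the first fundamental theorem for $L\oplus V^{\oplus j}$,
the equivariant maps $L\to V^{\otimes j}$ are generated by tensor products, in any
order, of vectors $Aw$ and copies of $\sum v^i\otimes v_i$.

For $x\in\g(W)$ nilpotent, the space $V=xW$ carries the nondegenerate form
$(xw,xw')_V=(w,xw')$, whose type is opposite to that of $W$. The restriction $y=x|_V$
is a nilpotent element of $\g(V)$, and $\rk y^j=m_{j+1}$. Repeating this, we obtain forms
on all of the spaces $V_j=x^jW$. Let $Z_x$ be the subscheme of
$\prod_{j\geq1}\Hom(V_{j-1},V_j)$ defined by the moment map equations
$A_jA_j^\ast=A_{j+1}^\ast A_{j+1}$ for $j\geq1$.

\begin{theorem}[Kraft and Procesi {\cite[Theorem 5.3 and Section 5.5]{KP82}}]
\label{thrm:KP}
The scheme $Z_x$ is a reduced complete intersection. The map
$(A_j)\mapsto A_1^\ast A_1$ identifies its quotient by $\prod_{j\geq1}G(V_j)$ with the
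reduced variety $\overline{O_x}$.
\end{theorem}

No normality is assumed or asserted in this theorem. We need only the following
consequence, in which $V=xW$ and $y=x|_V$.

\begin{corollary}
\label{cor:OneStep}
A polynomial $\varphi\in\C[\g(W)]$ lies in $I_x$ if and only if $\rho^\ast\varphi$ lies in
the ideal $\pi^\ast(I_y)\C[L]$.
\end{corollary}
\begin{proof}
By definition, $\C[Z_x]=\C[L]\otimes_{\C[\g(V)]}\C[Z_y]$. The reductive group
$G'=\prod_{j\geq2}G(V_j)$ acts trivially on $\C[L]$ and $\C[\g(V)]$. Theorem
\ref{thrm:KP} for $y$ therefore gives $\C[Z_x]^{G'}=\C[L]/\pi^\ast(I_y)\C[L]$. By Theorem
\ref{thrm:KP} for $x$, the kernel of $\C[\g(W)]\to\C[Z_x]$ is $I_x$.
\end{proof}

Finally, we recall the answer for the general linear group. It is used only in Section
\ref{sec:Arbitrary}.

\begin{theorem}[Weyman \cite{Weyman89}]
\label{thrm:Weyman}
Let $x\in\mathfrak{gl}_n$ be nilpotent, and define $a_r(x)$ by Equation
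\eqref{eq:Degrees}. The ideal of the closure of its $\GL_n$-orbit is generated by the
homogeneous parts of degree greater than $a_r(x)$ of the $(n-r)\times(n-r)$-minors of
$1-X$, for $r\geq0$.
\end{theorem}


\section{Descent of relations}
\label{sec:Descent}

In this section, we describe $I_x$ in terms of generators of $I_y$, and we compute
what this description does to $M_{r,p}$ and $P_{r,p}$. For $A\in L$, let
$A^\sharp\co\Lambda_s(V)\to\Lambda_s(W)$ be the pullback along $A\otimes1$. For
$\kappa\in\bigwedge(V\otimes\C^s)$ and $\phi\in\Lambda_s(V)$, define the contraction by
$\langle\kappa\con\phi,z\rangle=\langle\phi,\kappa\wedge z\rangle$.

\begin{proposition}
\label{prop:Descent}
Let $x\in\g(W)$ be nilpotent, $V=xW$ and $y=x|_V$. Suppose that $I_y$ is generated by
the entries of a family of equivariant polynomial maps $f\co\g(V)\to\Lambda_s(V)$, where
$s$ may depend on $f$. Then the ideal $\rho^\ast(I_x)$ of $\C[L]^{G(V)}$ is generated by
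the entries of the maps
\begin{equation}
\label{eq:Descended}
    A\longmapsto A^\sharp\big(\kappa\con f(AA^\ast)\big),
\end{equation}
where $f$ runs through the family and $\kappa$ through the products of basic bivectors.
\end{proposition}
\begin{proof}
By Corollary \ref{cor:OneStep} and the surjectivity of $\rho^\ast$, the ideal
$\rho^\ast(I_x)$ consists of the $G(V)$-invariants in $\pi^\ast(I_y)\C[L]$. Any element of
$\pi^\ast(I_y)\C[L]$ is a finite sum $\sum_f\langle f(AA^\ast),\psi_f(A)\rangle$, where each
$\psi_f\co L\to\bigwedge(V\otimes\C^s)$ is polynomial. If the sum is invariant, then
after applying the Reynolds operator we may take each $\psi_f$ to be equivariant. By
Theorem \ref{thrm:Fundamental}({\it ii.}), the sum is then a
$\C[L]^{G(V)}$-linear combination of the functions
\[
    \big\langle f(AA^\ast),\kappa\wedge(A\otimes1)z\big\rangle
    =\big\langle A^\sharp\big(\kappa\con f(AA^\ast)\big),z\big\rangle.
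\]
Conversely, these functions are invariant and lie in $\pi^\ast(I_y)\C[L]$.
\end{proof}

We treat the contraction and the pullback in \eqref{eq:Descended} in turn. The group
$\SL_2$ acts on $\Lambda_2(V)$ and $\Lambda_2(W)$ through $\C^2$. This action commutes
with $A^\sharp$, and it does not change the span of the entries of a map.

\begin{lemma}
\label{lem:Contract}
Consider $M_{r,p}$ and $P_{r,p}$ on $\g(V)$, and let $\kappa$ be a product of $k$ basic
bivectors, where $k\leq r$.
\begin{itemize}
\item[({\it i.})] For $s=2$, the map $\kappa\con M_{r,p}$ is a linear combination, with
constant coefficients, of $\SL_2$-translates of $M_{r-k,p}$.
\item[({\it ii.})] For $s=1$, the map $\kappa\con P_{r,p}$ is a constant multiple of
$P_{r-k,p}$. It is zero if $V$ is orthogonal and $k>0$.
\item[({\it iii.})] If $V$ is symplectic, then $P_{r,p}=0$ for $p>m-2r$.
\end{itemize}
For $k>r$, both contractions are zero.
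\end{lemma}
\begin{proof}
The last assertion holds because $M_{r,p}$ and $P_{r,p}$ are forms of degree $2r$. In
the rest of the proof, $\doteq$ denotes equality up to a nonzero constant factor.

Let $E$ be a vector space of dimension $2h$ with a volume form $\vol$. If
$B\in\bigwedge^2E$ is nondegenerate with inverse $\beta\in\bigwedge^2E^\ast$, then for
$0\leq r\leq h$,
\begin{equation}
\label{eq:Jacobi}
    \langle\vol,B^h\rangle\,\beta^r\doteq B^{h-r}\con\vol,
\end{equation}
with a factor that depends only on $h$ and $r$. This is seen in a basis in which $B$
takes its standard form.

To prove ({\it i.}), take $E=V\otimes\C^2$, and for $T\in\End(V)$ put
\[
    \widehat T=\sum_i(v^i\otimes c_1)\wedge(Tv_i\otimes c_2).
\]
Then $\langle\vol,\widehat T^{\,m}\rangle\doteq\det T$, and the inverse of $\widehat T$ is
$\pm(\xi,T^{-1}\eta)$. With $T=1-Y$ for $Y\in\g(V)$, Equation \eqref{eq:Jacobi} becomes
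$M_r(Y)\doteq(\widehat1-\widehat Y)^{m-r}\con\vol$. Hence $M_{r,p}=0$ for $p>m-r$, and
\begin{equation}
\label{eq:MDual}
    M_{r,p}(Y)\doteq\big(\widehat1^{\,m-r-p}\,\widehat Y^{\,p}\big)\con\vol
    \qquad\text{for }0\leq p\leq m-r.
\end{equation}
We may assume that $p$ is in this range. Then $\kappa\con M_{r,p}$ is obtained from
Equation \eqref{eq:MDual} by replacing $\widehat1^{\,m-r-p}$ with
$\kappa\,\widehat1^{\,m-r-p}$, which is a product of $e=m-(r-k)-p$ basic bivectors.

If $V$ is orthogonal, then every basic bivector is a multiple of
$\widehat1=\iota_{c_1,c_2}$, and $\kappa\con M_{r,p}$ is a multiple of $M_{r-k,p}$.

If $V$ is symplectic, then the basic bivectors span a copy of $S^2\C^2$, in which
$\widehat1$ corresponds to $c_1c_2$. The multiples of the $\SL_2$-translates of $c_1c_2$
are dense in $S^2\C^2$. By polarization, any product of $e$ basic bivectors is therefore
a linear combination of powers $(g\widehat1)^e$ with $g\in\SL_2$. On the other hand, the
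tensor $\sum v^i\otimes Yv_i$ is symmetric. Thus $\widehat Y$ lies in the summand
$S^2V\otimes\bigwedge^2\C^2$ of $\bigwedge^2E$ and is fixed by $\SL_2$. The form $\vol$ is
fixed as well, so
\[
    \big((g\widehat1)^e\,\widehat Y^{\,p}\big)\con\vol
    =g\Big(\big(\widehat1^{\,e}\,\widehat Y^{\,p}\big)\con\vol\Big)
    \doteq g\,M_{r-k,p}(Y).
\]
This proves ({\it i.}).

Now let $s=1$. If $V$ is orthogonal, the basic bivectors vanish, which gives
({\it ii.}) in this case. Let $V$ be symplectic, take $E=V$, and for $T$ self-adjoint put
$\widetilde T=\sum v^i\wedge Tv_i$. The square of
$\langle\vol,\widetilde T^{\,m/2}\rangle$ is a nonzero constant times $\det T$, and the
inverse of $\widetilde T$ is a nonzero constant times $(\xi,T^{-1}\xi)$. Take $T=1-Y^2$,
whose determinant is $\det(1-Y)^2$. For $2r\leq m$, Equations \eqref{eq:AltPart} and
\eqref{eq:Jacobi} give
$P_r(Y)\doteq(\widetilde1-\widetilde{Y^2})^{m/2-r}\con\vol$. This proves ({\it iii.}) and
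shows that the nonzero homogeneous parts of $P_r$ are among the
\[
    P_{r,2q}(Y)\doteq
    \big(\widetilde1^{\,m/2-r-q}\,(\widetilde{Y^2})^{q}\big)\con\vol,
    \qquad 0\leq q\leq m/2-r.
\]
Every basic bivector is a multiple of $\widetilde1$, and ({\it ii.}) follows.
\end{proof}

\begin{lemma}
\label{lem:Pullback}
Let $A\in L$, $X=A^\ast A$ and $Y=AA^\ast$. Then
\begin{align}
\label{eq:Up}
    A^\sharp M_{r,p}(Y)
    &=\sum_{i=0}^r\frac{(-1)^{r-i}}{(r-i)!}\,(\xi,\eta)^{r-i}\,M_{i,p+r}(X),
    \\
\label{eq:Down}
    M_{r,p}(X)
    &=\sum_{i=0}^r\frac{1}{(r-i)!}\,(\xi,\eta)^{r-i}\,A^\sharp M_{i,p-i}(Y).
\end{align}
The same identities hold with $P$ in place of $M$ and $(\xi,\xi)$ in place of
$(\xi,\eta)$. In that case, if $W$ is orthogonal, only the terms with $i=r$ occur.
\end{lemma}
\begin{proof}
We have $\det(1-Y)=\det(1-X)$ and $A^\ast(1-Y)^{-1}A=(1-X)^{-1}-1$. Hence
\[
    A^\sharp\big(\xi,(1-Y)^{-1}\eta\big)=\big(\xi,(1-X)^{-1}\eta\big)-(\xi,\eta).
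\]
Exponentiating, we obtain
\[
    \sum_rA^\sharp M_r(Y)=\exp\big(-(\xi,\eta)\big)\sum_rM_r(X).
\]
As polynomials in $A$, the terms $A^\sharp M_{r,p}(Y)$ and $M_{r,p}(X)$ are homogeneous
of degrees $2(p+r)$ and $2p$, respectively. Comparing the parts of a given exterior
degree and a given degree in $A$ yields Equation \eqref{eq:Up}. Equation
\eqref{eq:Down} follows in the same way after moving the exponential to the other side.
The identities for $P$ are obtained by substituting $\xi$ for $\eta$, and
$(\xi,\xi)=0$ when $W$ is orthogonal.
\end{proof}


\section{The relations of a nilpotent orbit closure}
\label{sec:Nilpotent}

In this section, we prove our main result.

\begin{theorem}
\label{thrm:Main}
Let $W$ be orthogonal or symplectic, let $x\in\g(W)$ be nilpotent, and let
$a_r=a_r(x)$ and $b_r=b_r(x)$ be as in Equation \eqref{eq:Degrees}. Then the ideal
$I_x$ of $\overline{O_x}$ is generated by the entries of
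\begin{equation}
\label{eq:AllGens}
    M_{r,p}\quad(r\geq0,\ p>a_r)
    \qquad\text{and}\qquad
    P_{r,p}\quad(r\geq0,\ p>b_r).
\end{equation}
It is already generated by the coefficients $M_{0,1},\dots,M_{0,n}$ of the
characteristic polynomial and the entries of
\begin{equation}
\label{eq:FewGens}
    M_{r,\,a_r+1}\qquad\text{and}\qquad P_{r,\,b_r+2}\qquad(1\leq r\leq n).
\end{equation}
\end{theorem}

Let $J_x$ be the ideal generated by the entries of the maps \eqref{eq:AllGens}. The
index $j=0$ in Equation \eqref{eq:Degrees} contributes no equations. Indeed, $M_{r,p}=0$
for $p>n-r$, and if $W$ is symplectic, then $P_{r,p}=0$ for $p>n-2r$ by Lemma
\ref{lem:Contract}({\it iii.}). In the next two lemmas, $W\neq0$, $V=xW$, $y=x|_V$ and
$m=m_1<n$. Recall that $\rk y^j=m_{j+1}$ and that the parity $\delta$ changes on passing
from $W$ to $V$.

\begin{lemma}
\label{lem:Vanish}
If $J_y\subset I_y$, then $J_x\subset I_x$.
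\end{lemma}
\begin{proof}
Let $M_{r,p}$ be a nonzero map in \eqref{eq:AllGens}, so that $p>m_j+r(j-1)$ for some
$j\geq1$. For $0\leq i\leq r$, we have
\[
    p-i>m_j+i(j-2)\geq a_i(y).
\]
By Equation \eqref{eq:Down}, the entries of $M_{r,p}\circ\rho$ lie in
$\pi^\ast(J_y)\C[L]$. Corollary \ref{cor:OneStep} shows that the entries of $M_{r,p}$ lie in
$I_x$.

Similarly, let $P_{r,p}\neq0$ with $p>m_j+r(j-2)$, where $j\geq1$ and
$j\equiv\delta\pmod 2$. If $j=1$, then $W$ is orthogonal, and only $i=r$ occurs in
Equation \eqref{eq:Down} for $P$. Hence $r(j-2)\geq i(j-2)$ for every $i$ that occurs,
whatever the value of $j$. It follows that $p-i>m_j+i(j-3)\geq b_i(y)$, and we conclude
as before.
\end{proof}

\begin{lemma}
\label{lem:Generate}
If $I_y=J_y$, then $I_x\subset J_x$.
\end{lemma}
\begin{proof}
We first check that $\ker\rho^\ast\subset J_x$, using Theorem
\ref{thrm:Fundamental}({\it i.}). If $V$ is orthogonal, the kernel is generated by the
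$(m+1)\times(m+1)$-minors of $X$. These are entries of $M_{n-m-1,\,m+1}$, and taking $j=1$
in Equation \eqref{eq:Degrees} shows that $a_r(x)\leq m$ for every $r$. If $V$ is
symplectic, then $W$ is orthogonal, and the kernel is generated by the entries of
$P_{r,r}=(\xi,X\xi)^r/r!$ for $r=m/2+1$. Taking $j=1$ gives $b_r(x)\leq m-r<r$.

It remains to show that $\rho^\ast(I_x)\subset\rho^\ast(J_x)$. We apply Proposition
\ref{prop:Descent} to the nonzero maps \eqref{eq:AllGens} for $y$.

\smallskip
\noindent\textbf{Case 1:} {\it $f=M_{r,p}$, where $p>m_{j+1}+r(j-1)$ for some $j\geq1$.}
By Lemma \ref{lem:Contract}({\it i.}), $\kappa\con f$ is zero or a linear combination of
$\SL_2$-translates of $M_{r',p}$ for some $r'\leq r$. As $A^\sharp$ commutes with $\SL_2$,
the entries of \eqref{eq:Descended} are entries of $A^\sharp M_{r',p}(AA^\ast)$. By Equation
\eqref{eq:Up}, these are linear combinations of entries of the $M_{i,p+r'}(A^\ast A)$ with
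$i\leq r'$. They lie in $\rho^\ast(J_x)$, because
\[
    p+r'>m_{j+1}+r(j-1)+r'\geq m_{j+1}+ij\geq a_i(x).
\]

\noindent\textbf{Case 2:} {\it $f=P_{r,p}$, where $p>m_{j+1}+r(j-2)$ for some $j\geq1$ with
$j+1\equiv\delta\pmod2$.}
By Lemma \ref{lem:Contract}({\it ii.}), $\kappa\con f$ is zero or a multiple of $P_{r',p}$
for some $r'\leq r$. If $j=1$, then $V$ is orthogonal, and we may assume $r'=r$. Hence
$r(j-2)\geq r'(j-2)$ for every value of $j$. By Equation \eqref{eq:Up} for $P$, the entries
of \eqref{eq:Descended} are linear combinations of entries of the $P_{i,p+r'}(A^\ast A)$
with $i\leq r'$. They lie in $\rho^\ast(J_x)$, because
\[
    p+r'>m_{j+1}+r'(j-1)\geq m_{j+1}+i(j-1)\geq b_i(x).
    \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:Main}]
If $W=0$, then $I_x=J_x=0$. By Lemmas \ref{lem:Vanish} and \ref{lem:Generate} and
induction on $n$, we have $I_x=J_x$ for every $W$ and every nilpotent $x$. This is the
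first assertion.

For the second, let $\theta$ be the derivation of $\Lambda_2(W)$ induced by letting $X$ act
on $W\otimes c_2$, so that $\theta(\xi,T\eta)=(\xi,TX\eta)$. Since
$(1-X)^{-1}X=(1-X)^{-1}-1$, we have $\theta M_r=rM_r-(\xi,\eta)M_{r-1}$ for $r\geq1$. That is,
\begin{equation}
\label{eq:RecM}
    r\,M_{r,p+1}=\theta M_{r,p}+(\xi,\eta)\,M_{r-1,p+1}.
\end{equation}
Let $\theta'$ be the derivation of $\Lambda_1(W)$ induced by $X^2$. As $X^2$ is
self-adjoint, $\theta'(\xi,T\xi)=2(\xi,TX^2\xi)$ whenever $T$ commutes with $X$. Applying
this to $T=X^\delta(1-X^2)^{-1}$, for which $TX^2=T-X^\delta$, gives
\begin{equation}
\label{eq:RecP}
    2r\,P_{r,p+2}=\theta'P_{r,p}+2(\xi,X^\delta\xi)\,P_{r-1,p+2-\delta}.
\end{equation}
Equation \eqref{eq:Degrees} shows that $a_{r-1}\leq a_r+1$ and
$b_{r-1}\leq b_r+2-\delta$. So if $p>a_r$, respectively $p>b_r$, then the last term of
Equation \eqref{eq:RecM}, respectively \eqref{eq:RecP}, involves one of the maps
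\eqref{eq:AllGens} with index $r-1$. Moreover, $a_0=b_0=0$, and $P_{r,p}=0$ unless
$p\equiv b_r\pmod2$. By induction on $r$, and for fixed $r$ on $p$, the entries of all the
maps \eqref{eq:AllGens} lie in the ideal generated by $M_{0,1},\dots,M_{0,n}$ and the
entries of \eqref{eq:FewGens}.
\end{proof}

As a first application, we consider the scheme-theoretic intersection of
$\overline{O_x}$ with a Cartan subalgebra $\mathfrak t$. For $\GL_n$, its coordinate ring was
described in \cite{DP,Tanisaki}, and Tanisaki also treated certain symplectic orbits.
Let $\ell=\lfloor n/2\rfloor$, and let $z_1,\dots,z_n$ be the weights of $\mathfrak t$ on $W$.
They are $\pm h_1,\dots,\pm h_\ell$, together with $0$ if $n$ is odd. We write
$\sigma_p$ for the elementary symmetric polynomials.

\begin{corollary}
\label{cor:Cartan}
Let $x\in\g(W)$ be nilpotent. The ideal of the scheme $\overline{O_x}\cap\mathfrak t$ in
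$\C[h_1,\dots,h_\ell]$ is generated by the polynomials
\begin{align*}
    &\sigma_p(z_i\mid i\notin S),
    &&S\subset\{1,\dots,n\},\quad p>a_{|S|}(x),
    \\
    &\sigma_q(h_i^2\mid i\notin S)\prod_{i\in S}h_i^\delta,
    &&S\subset\{1,\dots,\ell\},\quad 2q+\delta|S|>b_{|S|}(x).
\end{align*}
\end{corollary}
\begin{proof}
Use a basis of weight vectors. Up to constant factors, the nonzero coordinates of $M_r$
on $\mathfrak t$ are the products $\prod_{i\notin S}(1-z_i)$ with $|S|=r$. By Equation
\eqref{eq:AltPart}, those of $P_r$ are the products
$\prod_{i\in S}h_i^\delta\prod_{i\notin S}(1-h_i^2)$ with $|S|=r$. Now restrict the
generators \eqref{eq:AllGens}.
\end{proof}

The second application concerns $k$ particles in $\R^d$, with positions
$u_1,u_3,\dots,u_{2k-1}$ and momenta $u_2,u_4,\dots,u_{2k}$. Let $M_0$ be the quotient by
$\OO_d(\R)$ of the set on which the angular momentum $\sum_lu_{2l-1}\wedge u_{2l}$ vanishes.
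The scalar products $x_{i,j}=\langle u_i,u_j\rangle$ embed $M_0$ in the space of real
symmetric $2k\times2k$ matrices. Put
\[
    Q_{i,j}=\sum_{l=1}^k\big(x_{i,2l-1}\,x_{j,2l}-x_{i,2l}\,x_{j,2l-1}\big).
\]
The following confirms the expectation stated after \cite[Theorem 3.7]{CHS}. It uses only
one step of the induction above.

\begin{corollary}
\label{cor:Angular}
The ideal of all real polynomials in the $x_{i,j}$ that vanish on $M_0$ is generated by the
$Q_{i,j}$ if $d\geq k$. If $d<k$, it is generated by the $Q_{i,j}$ and the
$(d+1)\times(d+1)$-minors of $(x_{i,j})$. In particular, these ideals are prime and real.
\end{corollary}
\begin{proof}
Let $\Omega$ be the matrix of the standard symplectic form, and identify $(x_{i,j})$ with
$X=\Omega(x_{i,j})\in\mathfrak{sp}_{2k}(\R)$. The $Q_{i,j}$ span the entries of $X^2$. On $M_0$,
we have $X^2=0$ and $\rk X\leq m:=\min(d,k)$. The set $M_0$ is stable under
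$\Sp_{2k}(\R)$. It contains an element $x$ of rank $m$, obtained by taking $m$ orthonormal
positions and setting all other vectors to zero. Its Zariski closure in
$\mathfrak{sp}_{2k}(\C)$ is therefore the irreducible variety $\overline{O_x}$ of square-zero
elements of rank at most $m$.

Here $V$ is orthogonal and $y=0$. Thus $I_y$ is generated by the entries of
$f(Y)=(\xi,Y\xi)$, the basic bivectors vanish, and $A^\sharp f(AA^\ast)=(\xi,X^2\xi)$. By
Proposition \ref{prop:Descent} and Theorem \ref{thrm:Fundamental}({\it i.}), $I_x$ is generated
by the entries of $X^2$ and the $(m+1)\times(m+1)$-minors of $X$. These have real
coefficients, so they generate the real vanishing ideal of $M_0$. When $m=k$, the minors lie
in the ideal of the $Q_{i,j}$ by \cite[Proposition 3.5]{CHS}.
\end{proof}


\section{Arbitrary adjoint orbits}
\label{sec:Arbitrary}

In this section, we remove the hypothesis that $x$ is nilpotent.

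\begin{theorem}
\label{thrm:Arbitrary}
Let $W$ be orthogonal or symplectic, and let $x\in\g(W)$ be arbitrary. Then $I_x$ is generated
by linear combinations of minors of $X$, where the constant $1$ counts as a minor of size zero.
Explicit generators are given by \eqref{eq:Taylor} below.
\end{theorem}

We first restate Theorem \ref{thrm:Main} in terms of divisibility. For an endomorphism $X$ of
any vector space, and for $X\in\g(W)$, respectively, put
\begin{align*}
    F_r(X,t)&=\det(t-X)\,{\textstyle\bigwedge}^r(t-X)^{-1},
    \\
    H_r(X,t)&=\frac1{r!}\det(t-X)\,\big(\xi,X^\delta(t^2-X^2)^{-1}\xi\big)^r
        =\sum_pP_{r,p}(X)\,t^{\,n-(2-\delta)r-p}.
\end{align*}
Both are polynomials in $t$ whose coefficients have linear combinations of minors as entries.
On $\g(W)$, the coefficient of $t^{n-r-p}$ in $F_r$ has the same entries as $M_{r,p}$. For $x$
nilpotent, put
\[
    d_r(x)=\max_{j\geq0}\,(n-m_j-rj),
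    \qquad
    d'_r(x)=\max_{\substack{j\geq0\\ j\equiv\delta\ (\mathrm{mod}\ 2)}}
        \big(n-m_j-r(j-\delta)\big).
\]
These numbers are nonincreasing in $r$. Theorem \ref{thrm:Main} says that $I_x$ is generated by
the entries of the coefficients of $t^e$ in $F_r$ for $e<d_r(x)$ and in $H_r$ for $e<d'_r(x)$.
Theorem \ref{thrm:Weyman} says the same for $\GL_n$, with $F_r$ alone.

Now let $x$ be arbitrary. For an eigenvalue $\gamma$ of $x$, let $W_\gamma$ be the generalized
eigenspace, let $W'_\gamma$ be the sum of the other generalized eigenspaces, and let $x_\gamma$ be
the restriction of $x-\gamma$ to $W_\gamma$. The space $W_0$, which may be zero, is nondegenerate,
and $x_0\in\g(W_0)$. Let $J$ be the ideal generated by the entries of the coefficients of
\begin{equation}
\label{eq:Taylor}
    (t-\gamma)^e\ \text{ in }F_r(X,t)\ \text{ for }e<d_r(x_\gamma),
    \qquad
    t^e\ \text{ in }H_r(X,t)\ \text{ for }e<d'_r(x_0),
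\end{equation}
where $r\geq0$, $\gamma$ runs through the eigenvalues of $x$, and $F_r$ is expanded at $t=\gamma$.
This ideal is $G(W)$-stable.

\begin{proof}[Proof of Theorem \ref{thrm:Arbitrary}]
We show that $J=I_x$. Let $x=x_{\mathrm s}+x_{\mathrm n}$ be the Jordan decomposition. The
centralizer of $x_{\mathrm s}$ is $C=G(W_0)\times\prod\GL(W_\gamma)$, with one factor for each pair
$\pm\gamma$ of nonzero eigenvalues. Let $\mathfrak c$ be its Lie algebra. An element
$X\in\mathfrak c$ preserves each $W_\gamma$, and we write $X_\gamma$ and $X'_\gamma$ for the
restrictions of $X-\gamma$ to $W_\gamma$ and of $X$ to $W'_\gamma$. Then
\begin{equation}
\label{eq:Blocks}
\begin{split}
    F_r(X,t)&=\bigoplus_{i=0}^rF_i(X_\gamma,t-\gamma)\otimes F_{r-i}(X'_\gamma,t),
    \\
    H_r(X,t)&=\sum_{i=0}^rH_i(X_0,t)\wedge H_{r-i}(X'_0,t).
\end{split}
\end{equation}
Take $X=x$. Since $d_i\geq d_r$ and $d'_i\geq d'_r$ for $i\leq r$, the coefficients
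\eqref{eq:Taylor} vanish at $x$. By equivariance, $J\subset I_x$.

The conditions with $r=0$ force every point of the zero set of $J$ to have the same
characteristic polynomial as $x$. The semisimple part of such a point is $G(W)$-conjugate to
$x_{\mathrm s}$, so the closure of its orbit contains $x_{\mathrm s}$. The support of $I_x/J$ is
closed, $G(W)$-stable and contained in the zero set of $J$. It is therefore enough to show that
$I_x=J$ locally at $x_{\mathrm s}$.

The action map $G(W)\times\mathfrak c\to\g(W)$ is smooth at $(1,x_{\mathrm s})$, because
$\g(W)=[\g(W),x_{\mathrm s}]\oplus\mathfrak c$. The pullback of a $G(W)$-stable ideal under this map
is generated by its restriction to $\mathfrak c$. By faithful flatness, it suffices to prove that
$I_xR\subset JR$, where $R$ is the local ring of $\mathfrak c$ at $x_{\mathrm s}$.

The block with $i=r$ in the first line of Equation \eqref{eq:Blocks} is
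$F_r(X_\gamma,t-\gamma)\det(t-X'_\gamma)$, and $\det(t-X'_\gamma)$ is a unit of
$R[[t-\gamma]]$. Hence $JR$ contains the entries of the coefficients of $(t-\gamma)^e$ in
$F_r(X_\gamma,t-\gamma)$ for $e<d_r(x_\gamma)$. Likewise, the restriction of $H_r(X,t)$ to $W_0$ is
$H_r(X_0,t)\det(t-X'_0)$. Hence $JR$ contains the entries of the coefficients of $t^e$ in
$H_r(X_0,t)$ for $e<d'_r(x_0)$.

The variety $\overline{C\cdot x}\subset\mathfrak c$ is a translate of the product of the closures of
the orbits of the $x_\gamma$ under the factors of $C$. By Theorems \ref{thrm:Main} and
\ref{thrm:Weyman}, its ideal is generated by the polynomials just found in $JR$. As
$\overline{C\cdot x}\subset\overline{O_x}$, this ideal contains the restriction of $I_x$ to
$\mathfrak c$. Thus $I_xR\subset JR$.
\end{proof}


\section{Explicit computations}
\label{sec:Computations}

We now write out the generators \eqref{eq:FewGens} in a few cases, using Equation
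\eqref{eq:Explicit}. Orbits are labeled by their Jordan types. The orbit closures in the first two
examples are not normal \cite{KP82}.

\subsection{The orbit $(3,2,2)$ in $\mathfrak{so}_7$}
Here $(m_1,m_2,m_3)=(4,1,0)$. We find $(a_1,a_2)=(2,3)$, $a_r=7-r$ for $r\geq3$, and
$(b_1,b_2,b_3)=(1,2,1)$. The maps $P_{1,3}$ and $P_{2,4}$ are obtained from $M_{1,3}$ and $M_{2,4}$
by substitution, so only $M_{1,3}$, $M_{2,4}$ and $P_{3,3}$ are needed besides the invariants. The
ideal is generated by $\tr X^2$, the entries of $X^3$, the $6\times6$ Pfaffians of $X$, and the
$2\times2$-minors of $X^2$.

\subsection{The orbit $(3,3,1,1)$ in $\mathfrak{sp}_8$}
Here $(m_1,m_2,m_3)=(4,2,0)$, $(a_1,a_2,a_3)=(2,4,4)$ and $b_1=b_2=b_3=2$. Modulo the invariants,
$M_{2,5}$ and $P_{1,4}$ have their entries in the ideal of the entries of $X^3$. The ideal is
generated by $\tr X^2$, the entries of $X^3$, the $4\times4$ Pfaffians of the alternating form
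$(w,X^2w')$, and the $5\times5$-minors of $X$.

The Pfaffians cannot be omitted. On $\mathfrak t$, the equations of Theorem \ref{thrm:Weyman} of
degree at most four lie in the ideal generated by $h_1^2+\dots+h_4^2$ and the $h_i^3$. This ideal
does not contain the Pfaffian $h_1^2h_2^2$. Hence the intersection of $\mathfrak{sp}_8$ with the
closure of the $\GL_8$-orbit of type $(3,3,1,1)$ is not reduced.

\subsection{The orbit $(4,2,2)$ in $\mathfrak{sp}_8$}
Here $(m_1,m_2,m_3,m_4)=(5,2,1,0)$, $(a_1,a_2,a_3)=(3,4,5)$ and $b_1=b_2=b_3=2$. The ideal is
generated by $\tr X^2$ and the entries of
\[
    X^4,\qquad(\xi,X^2\xi)^2,\qquad(\xi,X^2\eta)(\xi,X^3\eta).
\]
The last of these consists of the mixed $2\times2$-minors of $X^2$ and $X^3$.


\end{document}
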